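\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\ssl}{\operatorname{sl}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\EH}{\mathit{EH}}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\xist}{\xi_{\mathrm{st}}}

\begin{document}

\title{Transverse positive alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Etnyre, Ng, and V\'ertesi proved that the positive twist knot with $2n+1$ crossings has $\lceil n/2\rceil$ transverse representatives with maximal self-linking number. We classify the transverse representatives with maximal self-linking number of every positive alternating link. Before one divides by the symmetries of the link, their number is the leading coefficient of the Alexander polynomial. They are distinguished by the rotation numbers of Legendrian unknots in their complements, and in the case of a knot they all have the same stabilization. We also classify the Legendrian representatives of these knots that have negative Thurston--Bennequin number and attain the Bennequin bound. The proofs use convex surfaces, a contact analogue of Menasco's meridian lemma, and sutured Floer homology.
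\end{abstract}

\maketitle

\section{Introduction}

All links in this paper are oriented, and all Legendrian and transverse links lie in $S^3$ with its tight contact structure $\xist$.

A \emph{positive alternating link}, also called a special alternating link, is a link $K$ with a connected alternating diagram $D$ whose crossings are all positive. The Seifert circles of $D$ bound disjoint disks in the projection sphere. Joining these disks by a half-twisted band at each crossing gives a Seifert surface $F$ of minimal genus. The spine of $F$ is a connected plane bipartite graph $G$, and every such graph occurs. Two vertices joined by $n$ edges give the $(2,n)$ torus link, and a cycle of length $2n$ with one edge doubled gives the twist knot $K_{-2n}$ of \cite{ENV}. Other graphs give hyperbolic knots of arbitrarily large genus and bridge number. If $D$ has $c$ crossings and $s$ Seifert circles, then the maximal self-linking number of $K$ is $-\chi(F)=c-s$.

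Transverse unknots, torus knots, and figure eight knots are determined by their self-linking numbers \cite{El93,EH01}. Knot types for which this fails were found by Birman and Menasco \cite{BM} and by Etnyre and Honda \cite{EH05}. Ozsv\'ath and Stipsicz \cite{OS} showed that it fails for twist knots, and Etnyre, Ng, and V\'ertesi \cite{ENV} then classified all Legendrian and transverse twist knots. Later work treats certain cables and satellites \cite{ELT,EV} and gives bounds for families of two-bridge knots \cite{Fo,FV}. The upper bounds in these papers rest on an essential torus or a four-punctured sphere, along which the knot is cut into simple pieces.

Less is known when no such surface is available. Etnyre and Van Horn-Morris \cite{EVHM} proved that a fibered link has at most one transverse representative attaining the Bennequin bound. Dynnikov and Prasolov \cite{DP} gave an algorithm that compares two given Legendrian or transverse links. In this paper we list the representatives with maximal self-linking number for all positive alternating links at once.

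The answer is simplest if symmetries are dealt with separately. A \emph{marked} representative of $K$ is a link $L$ together with a diffeomorphism $\psi\colon(S^3,K)\to(S^3,L)$ that preserves both orientations. An isotopy of marked transverse (or Legendrian) links is a path $\psi_t$ such that each $\psi_t(K)$ is transverse (or Legendrian). Let $\Sym(K)$ be the group of isotopy classes of diffeomorphisms of $(S^3,K)$ that preserve both orientations. It acts on the marked isotopy classes, and the orbits are the usual isotopy classes. We use the marking to regard $F$ and $G$ as a Seifert surface for $L$ and its spine. Finally, let $a(K)$ be the absolute value of the leading coefficient of the one-variable Alexander polynomial of $K$.

\begin{theorem}[Classification of maximal transverse representatives]\label{thm:main}
Let $K$ be a positive alternating link.
\begin{enumerate}
\item\label{main1} Up to isotopy, $K$ has exactly $a(K)$ marked transverse representatives with maximal self-linking number.
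\item\label{main2} Let $T$ be such a representative, and let $\gamma$ be an oriented simple cycle of $G$ with $2k$ edges. Then $\gamma$ is isotopic in $S^3\setminus T$ to a Legendrian unknot with $\tb=-k$, and all such unknots have the same rotation number $\rho_T(\gamma)$. The function $\rho_T$ determines $T$ up to marked isotopy.
\item\label{main3} If $K$ is a knot, then the stabilizations of these $a(K)$ representatives are all isotopic.
\end{enumerate}
\end{theorem}

The representatives and their functions $\rho_T$ are given explicitly in Section~\ref{sec:class}.

\begin{corollary}\label{cor:unmarked}
The transverse isotopy classes of type $K$ with maximal self-linking number are the orbits of $\Sym(K)$ on a set with $a(K)$ elements. In particular, there are exactly $a(K)$ of them if $\Sym(K)$ is trivial, and $K$ is transversely nonsimple whenever $a(K)>|\Sym(K)|$.
\end{corollary}

Recall that $\Sym(K)$ is finite when $K$ is hyperbolic. A symmetry that preserves $G$ acts by pulling back $\rho_T$. For the twist knot $K_{-2n}$ we have $a=n$, and the value of $\rho_T$ on the long cycle runs through $1-n,3-n,\dots,n-1$. The symmetry of order two changes its sign, which accounts for the number $\lceil n/2\rceil$ in \cite{ENV}.

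The same argument determines the two outer edges of the Legendrian mountain range below height zero.

\begin{theorem}[Legendrian representatives attaining the Bennequin bound]\label{thm:leg}
Let $K$ be a positive alternating knot of genus $g$. For each $t<0$ and each choice of sign, $K$ has exactly $a(K)$ marked Legendrian representatives with
\[
(\tb,\rot)=\bigl(t,\ \pm(2g-1-t)\bigr).
\]
They remain distinct after any number of stabilizations of that sign.
\end{theorem}

These results cover a far larger class of knots than \cite{ENV}, but they say less about each one. We do not classify the transverse representatives with smaller self-linking number, and we do not claim that they destabilize. Nor do we classify the Legendrian representatives with maximal Thurston--Bennequin number. The count $\lceil n^2/2\rceil$ for twist knots suggests that there are $a(K)^2$ marked ones, and we leave this open.

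When the Bennequin bound is attained, a convex Seifert surface is as simple as possible except that its negative region may contain annuli. Our main step, postponed to Section~\ref{sec:norm}, removes these annuli without changing the Legendrian link. For fiber surfaces this is done in \cite{HKM03,EVHM} by using the product structure of the complement, which we do not have. Iida and Suzuki \cite{IS} recently proved that every link type attaining the Bennequin bound is strongly quasipositive. That is a statement about the smooth link type, whereas a classification must keep track of the given representative. Our argument follows an annulus through the crossings of $D$ and shows that it can never close up. It was suggested by Menasco's lemma that a closed incompressible surface in an alternating link complement contains a meridian \cite{Me}, and by the spiralling dividing curves of Colin, Giroux, and Honda \cite{CGH}.

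Once the annuli are gone, the upper bound follows from K\'alm\'an and Mathews' count of the tight contact structures on the complement of $F$ \cite{KM}. For the lower bound we show that $\rho_T$ is an invariant, using contact $(+1)$-surgery in the manner of \cite{OS}. The theorems are deduced in Section~\ref{sec:class}, after the preliminaries in Section~\ref{sec:back}.

\section{Background and Preliminary Results}\label{sec:back}

We collect what we need about convex surfaces, about the complement of $F$, and about the contact invariant in sutured Floer homology.

\subsection{Convex surfaces and bypasses}
Our references are \cite{Gi,Ho00,EH01}. For a link, $\tb$, $\rot$, and $\ssl$ denote the total invariants. The transverse pushoff of a Legendrian link has $\ssl=\tb-\rot$. Every transverse link is such a pushoff, and two Legendrian links have isotopic pushoffs exactly when they are isotopic after negative stabilizations \cite{EFM}. This is proved by $C^0$-small approximation of links and isotopies, so it respects markings.

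Let $\Sigma\subset(S^3,\xist)$ be a convex surface with dividing set $\Gamma$ and positive and negative regions $R_\pm$. If $\Sigma$ is a sphere then $\Gamma$ is connected, and otherwise no closed component of $\Gamma$ bounds a disk in $\Sigma$. A graph $C\subset\Sigma$ transverse to $\Gamma$ can be Legendrian realized if every component of $\Sigma\setminus(C\cup\Gamma)$ touches $\Gamma$. Isotoping $C$ through graphs transverse to $\Gamma$ does not change the Legendrian isotopy class of the result, and pushing a finger of an edge across $\Gamma$ stabilizes that edge. Along a closed Legendrian curve $C\subset\Sigma$ the contact planes twist $-\frac12|C\cap\Gamma|$ times relative to $\Sigma$. If $C$ is the oriented boundary of a subsurface $Q$, then
\begin{equation}\label{eq:rot}
\rot(C)=\chi(R_+\cap Q)-\chi(R_-\cap Q).
\end{equation}

An \emph{attaching arc} is an arc $\delta\subset\Sigma$ that meets $\Gamma$ transversely in three points $r_1,r_2,r_3$, where $r_1$ and $r_3$ are its ends. Suppose that a bypass is attached along $\delta$. Look at $\Sigma$ from the side of the bypass, with $\delta$ running from left to right across three vertical strands of $\Gamma$. Pushing $\Sigma$ across the bypass replaces these strands by three arcs. One joins the upper ends of the first two strands, one joins the lower ends of the last two, and one joins the two remaining ends. After a small isotopy, a curve that contained $\delta$ meets the new dividing set in two fewer points.

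The existence of a bypass along $\delta$ is not affected by an isotopy of $\Sigma$ through convex surfaces. By tightness, there cannot be bypasses along $\delta$ on both sides of $\Sigma$. Suppose that $E$ is a convex disk that meets $\Sigma$ transversely along its Legendrian boundary and has at least two dividing arcs. Then at least two of these arcs are boundary parallel. Each of them straddles one point of $\partial E\cap\Gamma$, and gives a bypass whose attaching arc lies in $\partial E$ and has that point in the middle.

Now let $S$ be a convex sphere, viewed from one of the balls $U$ that it bounds. Its regions $R_\pm$ are disks. A \emph{segment} is an oriented arc $e$ that is properly embedded in one of them. Such an arc cuts that disk in two, so every point of $\Gamma\setminus\partial e$ lies either \emph{to the left} or \emph{to the right} of $e$. An attaching arc consists of two segments, $e_1$ from $r_1$ to $r_2$ and $e_2$ from $r_2$ to $r_3$.

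\begin{lemma}\label{lem:sphere}
There is a bypass in $U$ along $\delta$ if and only if the corresponding move leaves $\Gamma$ connected. If there is no such bypass, then:
\begin{enumerate}
\item\label{sph1} every point of $\Gamma\setminus\delta$ to the left of $e_1$ is to the left of $e_2$;
\item\label{sph2} the points of $\Gamma$ near $r_3$ are to the right of $e_1$, and those near $r_1$ are to the left of $e_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_{ij}$ be the component of $\Gamma\setminus\delta$ that joins $r_i$ to $r_j$. The arcs $A_{12}$ and $A_{23}$ leave $r_2$ on opposite sides of $\delta$. Suppose that $A_{12}$ is to the right of $e_1$. Then the move described above gives a connected curve and is a trivial bypass move. Trivial bypasses exist in any invariant neighborhood of $S$ \cite{Ho02}. If instead $A_{12}$ is to the left of $e_1$, then the move gives three curves, so tightness forbids the bypass. In this case the points to the left of $e_1$ form $A_{12}$ and the points to the right of $e_2$ form $A_{23}$. Both assertions follow.
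\end{proof}

\subsection{Hypertrees and the complement of $F$}\label{sub:hyper}
Call a vertex of $G$ \emph{positive} or \emph{negative} according as its Seifert circle runs counterclockwise or clockwise around it. Every edge joins a positive vertex to a negative one. The band of $F$ along an edge makes a negative half twist, so $F$ gives framing $-k$ to a simple cycle with $2k$ edges.

Let $B$ be the plane bipartite graph whose vertices are the positive vertices and the faces of $G$, with one edge for each corner of a face at a positive vertex. A spanning tree $\tau$ of $B$ defines a function on the faces of $G$ by
\[
h_\tau(f)=\deg_\tau(f)-1.
\]
The functions that arise in this way are called \emph{hypertrees} \cite{Ka}. The sum of the values of $h_\tau$ is one less than the number of positive vertices, so it does not depend on $\tau$.

Let $H$ be the handlebody $F\times[-1,1]$ with its corners rounded, so that $K=\partial F\times\{0\}$ lies on $\partial H$. Let $N$ be the closure of $S^3\setminus H$.

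\begin{theorem}[K\'alm\'an and Mathews \cite{KM}]\label{thm:KM}
The number of hypertrees is $a(K)$. This is also the number of tight contact structures on $N$ with a fixed convex boundary whose dividing set is $K$, up to isotopy relative to the boundary.
\end{theorem}

\subsection{The contact invariant and rotation numbers}
We use coefficients in $\mathbb Z/2$. Let $(M,\xi)$ be a compact contact manifold with convex boundary and dividing set $\Gamma$. Honda, Kazez, and Mati\'c \cite{HKM09} define a class $\EH(\xi)\in\SFH(-M,-\Gamma)$. It lies in the summand of the relative $\mathrm{Spin}^c$ structure determined by $\xi$.

Call a convex surface with Legendrian boundary \emph{standard} if $R_-$ is a union of half-disks, each cut off by a single dividing arc, with at least one on every boundary component.

\begin{theorem}[Honda, Kazez, and Mati\'c \cite{HKM09}; Juh\'asz \cite{Ju}]\label{thm:EH}
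The class $\EH$ has the following properties.
\begin{enumerate}
\item\label{EH1} If $(M,\xi)$ embeds in $(S^3,\xist)$, then $\EH(\xi)\ne0$.
\item\label{EH2} If cutting $M$ along a properly embedded standard surface gives a contact manifold with nonzero invariant, then $\EH(\xi)\neq0$.
\item\label{EH3} Let $M'$ be the result of surgery on a framed link in the interior of $M$. The framed link determines a map $\SFH(-M,-\Gamma)\to\SFH(-M',-\Gamma)$. If the link is Legendrian and the surgery is contact $(+1)$-surgery, with result $\xi'$, then this map sends $\EH(\xi)$ to $\EH(\xi')$.
\end{enumerate}
\end{theorem}

The map in \eqref{EH3} is a cobordism map and does not depend on $\xi$. It is natural under diffeomorphisms, and a diffeomorphism that is isotopic to the identity relative to the boundary acts trivially \cite{Ju,JTZ}.

The next result holds for any link type.

\begin{proposition}\label{prop:rot}
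Let $L$ be a Legendrian link with a standard convex Seifert surface $\Sigma$, and let $\gamma_0$ be a Legendrian knot in the interior of $R_+(\Sigma)$ with $\tb(\gamma_0)\neq0$. Let $\gamma_1$ be a Legendrian knot that is smoothly isotopic to $\gamma_0$ in $S^3\setminus L$ and has the same Thurston--Bennequin number. Then $\rot(\gamma_1)=\rot(\gamma_0)$.
\end{proposition}

\begin{proof}
Let $(M,\xi)$ be the complement of a standard neighborhood of $L$, chosen thin enough to miss the isotopy. We may assume that $\Sigma\cap M$ is standard. Fix $q\ge1$, and let $(M_i,\xi_i)$ be the result of contact $(+1)$-surgery on $q$ Legendrian pushoffs of $\gamma_i$.

We first show that $\EH(\xi_0)\ne0$. Place the pushoffs of $\gamma_0$ at distinct positive levels of an invariant neighborhood $\Sigma\times\mathbb R$. Then $\Sigma\cap M$ survives as a standard surface in $M_0$. As on the page of an open book \cite{Et}, each surgery amounts to cutting along its level and regluing by an exact symplectic Dehn twist supported in $R_+$. This twist lifts to a contactomorphism of $\Sigma\times\mathbb R$ that commutes with translations. Cutting $M_0$ along $\Sigma$ therefore gives the same contact manifold as cutting $M$ along $\Sigma$. That manifold embeds in $S^3$, so $\EH(\xi_0)\ne0$ by parts \eqref{EH1} and \eqref{EH2} of Theorem~\ref{thm:EH}.

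The two framed surgery links are related by an isotopy of $M$ that fixes the boundary. Use it to identify $M_0$ with $M_1$. By part \eqref{EH3}, the classes $\EH(\xi_0)$ and $\EH(\xi_1)$ are images of $\EH(\xi)$ under the same map. They are therefore equal and nonzero, so $\xi_0$ and $\xi_1$ have the same relative $\mathrm{Spin}^c$ structure. After we glue back the neighborhood of $L$, they have the same Euler class on the resulting closed manifold $Y$.

Put $b=\tb(\gamma_0)$. The group $H_1(Y)$ is generated by the meridians $\mu_1,\dots,\mu_q$ of the surgery curves, with relations $\mu_j+b(\mu_1+\dots+\mu_q)=0$. Thus the $\mu_j$ all equal one generator $\mu$, and $H_1(Y)\cong\mathbb Z/(1+qb)$. The Euler class of $\xi_i$ is dual to $q\rot(\gamma_i)\mu$ by \cite{DGS}. Since $q$ is prime to $1+qb$, the number $1+qb$ divides $\rot(\gamma_1)-\rot(\gamma_0)$. This holds for every $q$, and $b\ne0$, so the difference is zero.
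\end{proof}

\section{The Classification of Maximal Representatives}\label{sec:class}

Here we prove Theorems~\ref{thm:main} and~\ref{thm:leg}. Call a marked Legendrian representative $L$ of $K$ \emph{sharp} if $\tb(L)-\rot(L)=c-s$ and the twisting of the contact planes relative to $F$ is negative along every component. Each marked transverse representative with $\ssl=c-s$ is the pushoff of a sharp link. We need the following result, which is proved in Section~\ref{sec:norm}.

\begin{theorem}\label{thm:standard}
If $L$ is sharp, then after an isotopy of marked Legendrian links the surface $F$ is convex and standard.
\end{theorem}

This gives the upper bound.

\begin{lemma}\label{lem:upper}
Up to marked isotopy, there are at most $a(K)$ sharp links with prescribed twisting along each component.
\end{lemma}

\begin{proof}
The twisting numbers determine a standard dividing set on $F$ up to isotopy. By Theorem~\ref{thm:standard} and Giroux's flexibility theorem, each of the links in question can be represented by a marking $\psi$ for which $\psi^*\xist$ is one fixed invariant structure near $H$.

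Consider the dividing set of $\partial H$. Rounding the corners joins each end of a dividing arc on $F\times\{1\}$ to the next end on $F\times\{-1\}$. The boundary parallel arcs along each component of $\partial F$ therefore combine into one curve parallel to that component. So the dividing set of $\partial H$ is isotopic to $K$, and by Theorem~\ref{thm:KM} there are at most $a(K)$ possibilities for $\psi^*\xist$ on $N$.

Suppose that $\psi_0$ and $\psi_1$ give the same one. After an isotopy supported in $N$, the map $\psi_1\psi_0^{-1}$ is a coorientation-preserving contactomorphism of $S^3$. It is contact isotopic to the identity \cite{El92}, so the two marked links are isotopic.
\end{proof}

\begin{lemma}\label{lem:rho}
For every marked transverse representative $T$ with $\ssl=c-s$, the function $\rho_T$ of Theorem~\ref{thm:main} is well defined and is invariant under marked isotopy.
\end{lemma}

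\begin{proof}
Let $\gamma$ be a simple cycle with $2k$ edges. Choose a sharp link $L$ with pushoff $T$, and make $F$ standard. We can isotope $\gamma$ into $R_+$. It is nonzero in $H_1(F)$, so every component of $F\setminus\gamma$ contains a component of $\partial F$ and hence a dividing arc. Thus $\gamma$ has a Legendrian realization $\gamma_0\subset R_+$, and $\tb(\gamma_0)=-k$. This proves existence.

Given two Legendrian unknots with $\tb=-k$ that are isotopic to $\gamma$ in $S^3\setminus T$, choose $L$ so close to $T$ that it misses both isotopies. By Proposition~\ref{prop:rot}, both unknots have the rotation number of $\gamma_0$. Invariance holds because a transverse isotopy extends to an ambient contact isotopy.
\end{proof}

We next construct the representatives, using the dividing curves that K\'alm\'an and Mathews associate to spanning trees. Draw $D$, $G$, and $B$ on a sphere $S$, so that each edge of $G$ passes through its crossing and each edge of $B$ crosses $D$ once. Write $D_v$ for the face of $D$ that contains the vertex $v$ of $G$.

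Let $\tau$ be a spanning tree of $B$. For each edge of $G$, add to $\tau$ the half-edge running from the positive vertex to the crossing. The result is again a tree. Let $R_\tau$ be a thin regular neighborhood of it. Embed $S$ as a convex sphere, cooriented upward, whose positive region is the disk $R_\tau$.

Every face of the graph $D\cup G$ meets the dividing curve $\Gamma=\partial R_\tau$, so we can Legendrian realize this graph. Each crossing lies in $R_+$, and three Legendrian arcs pass through it. Push the overstrand slightly up and the understrand slightly down by Legendrian isotopies. We obtain a marked Legendrian representative $L_\tau$ of $K$, with a Legendrian copy of $G$ in its complement. Let $T_\tau$ be the pushoff of $L_\tau$.

\begin{lemma}\label{lem:models}
We have $\ssl(T_\tau)=c-s$. If an oriented simple cycle $\gamma$ of $G$ has the disk $Q\subset S$ on its left, then
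\[
\rho_{T_\tau}(\gamma)=n(\gamma)-2\sum_{f\subset Q}h_\tau(f),
\]
where $n(\gamma)$ does not depend on $\tau$. In particular, $\rho_{T_\tau}$ and $h_\tau$ determine each other.
\end{lemma}

\begin{proof}
Suppose that the Seifert circle $\partial D_v$ meets $\Gamma$ in $2N_v$ points. The framing that $S$ gives to $L_\tau$ is the writhe $c$, so $\tb(L_\tau)=c-\sum_vN_v$.

Near a crossing, projection to $S$ identifies $\xist$ with $TS$. The oriented resolution of a crossing preserves the total winding of the tangent vector. Hence $\rot(L_\tau)$ is the sum of the rotation numbers of the Seifert circles. If $v$ is positive, then $D_v$ contains one positive region and $N_v$ negative regions. If $v$ is negative, then the signs of the regions are exchanged, and the circle is oriented clockwise. In both cases \eqref{eq:rot} gives rotation number $1-N_v$. It follows that $\tb(L_\tau)-\rot(L_\tau)=c-s$.

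Each edge of $G$ crosses $\Gamma$ once. A simple cycle with $2k$ edges in the Legendrian copy of $G$ thus has $\tb=-k$ once its corners are smoothed, and it computes $\rho_{T_\tau}$. A face $f$ of $G$ with $2k_f$ sides is cut by $\Gamma$ into $k_f+1$ disks. Of these, $k_f-h_\tau(f)$ are positive. So $f$ contributes $k_f-1-2h_\tau(f)$ to \eqref{eq:rot}. The contributions of the edges and vertices inside $Q$ do not depend on $\tau$, and the formula follows.

Finally, the complement of the closure of a face is a disjoint union of open disks bounded by simple cycles. Since the sum of all values of $h_\tau$ is fixed, the formula determines each value.
\end{proof}

To compare stabilizations, choose a face of $G$ as the root of $B$. Every other vertex of $B$ then has a \emph{parent edge} in $\tau$, namely the first edge of its path to the root.

\begin{lemma}\label{lem:stab}
Let $K$ be a knot. Suppose that the spanning trees $\tau$ and $\tau'$ differ only in the parent edge of one positive vertex $v$. Then the positive stabilizations of $L_\tau$ and $L_{\tau'}$ are isotopic as marked knots.
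\end{lemma}

\begin{proof}
Let $\kappa$ and $\kappa'$ be the parent edges of $v$ in $\tau$ and $\tau'$. The graph $\tau\cup\tau'$ has a single cycle, and this cycle contains both of them. So $R=R_\tau\cup R_{\tau'}$ is an annulus. Its intersection with $D_v$ is a star, with one arm for each edge of $G\cup\tau\cup\tau'$ at $v$.

Divide the cyclically ordered arms into two intervals $I$ and $I'$, with $\kappa\in I$ and $\kappa'\in I'$. Cut the star along a short arc that separates $I$ from $I'$. This turns $R$ into a disk $R_I$. Taking $R_I$ as the positive region, realize $D$ and resolve its crossings as before. Call the resulting knot $L_I$.

Moving one arm from $I'$ to $I$ changes the dividing curve by a bypass move, made from one side of $S$, inside $D_v$. The curve stays connected, so the bypass exists by Lemma~\ref{lem:sphere}. Its attaching arc is disjoint from $D$, so pushing $S$ across it does not move the Legendrian graph $D$. Any two choices of $I$ are related by such moves and their inverses. Hence the marked isotopy class of $L_I$ does not depend on $I$.

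When $I=\{\kappa\}$, the disk $R_I$ is obtained from $R_{\tau'}$ by pushing a finger along $\kappa$ across one edge of $D$. So $L_I$ is a stabilization of $L_{\tau'}$. The finger adds a positive region to $D_v$, which shows that the stabilization is positive. In the same way, $L_I$ is a positive stabilization of $L_\tau$ when $I'=\{\kappa'\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Any finite set of marked transverse representatives with $\ssl=c-s$ consists of pushoffs of sharp links. After negative stabilizations, these links have the same twisting numbers. By Lemma~\ref{lem:upper}, there are therefore at most $a(K)$ marked isotopy classes. By Lemma~\ref{lem:models} and Theorem~\ref{thm:KM}, the invariant $\rho$ of Lemma~\ref{lem:rho} takes $a(K)$ different values on the links $T_\tau$. This proves \eqref{main1} and \eqref{main2}. It also shows that every class contains some $T_\tau$, and that the class of $T_\tau$ depends only on $h_\tau$.

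For \eqref{main3}, let $\tau$ and $\tau'$ be any two spanning trees. Take the vertices of $B$ other than the root in order of increasing distance from the root in $\tau'$. Starting from $\tau$, give each vertex in turn its parent edge from $\tau'$. At every stage we have a spanning tree, because following parent edges from any vertex leads into the part of $\tau'$ that has already been built.

A change at a face does not alter the hypertree, so it does not alter the marked transverse knot. A change at a positive vertex does not alter the stabilization of that knot, by Lemma~\ref{lem:stab}. Thus $T_\tau$ and $T_{\tau'}$ have isotopic stabilizations.
\end{proof}

Corollary~\ref{cor:unmarked} follows by forgetting the markings.

\begin{proof}[Proof of Theorem~\ref{thm:leg}]
Reversing the orientation of $K$ preserves the hypothesis and the number $a(K)$, so we need only treat the case $\tb-\rot=2g-1$. Lemma~\ref{lem:upper} gives at most $a(K)$ marked classes with $\tb=t$.

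Conversely, stabilize $L_\tau$ negatively until $\tb\le t$, and make $F$ standard. If $\tb<t$, then a half-disk of $R_-$ gives a negative destabilization. Repeating this, we reach a marked knot with $\tb=t$ and pushoff $T_\tau$. These knots represent $a(K)$ different transverse classes, so they are distinct and remain so under negative stabilization.
\end{proof}

\section{Normalizing the Seifert Surface}\label{sec:norm}

It remains to prove Theorem~\ref{thm:standard}. For each crossing $x$ of $D$, let $c_x\subset F$ be the vertical arc from the understrand to the overstrand. These \emph{crossing arcs} cut $F$ into disks $F_v$, one for each vertex of $G$. We first choose a convex position of $F$ whose closed dividing curves meet the crossing arcs as little as possible. We then examine this position from the ball above the diagram.

\subsection{The dividing set of $F$}
Let $L$ be sharp. Its twisting is negative, so we can make $F$ convex, and then every component of $L$ meets the dividing set. The following observation is well known; compare \cite{EVHM}.

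\begin{lemma}\label{lem:annuli}
Each component of $R_-$ is either a half-disk cut off by one dividing arc, or an annulus in the interior of $F$.
\end{lemma}

\begin{proof}
Let $m$ be the number of dividing arcs. Then $\tb(L)=-m$ and $\chi(R_+)+\chi(R_-)=\chi(F)+m$. By \eqref{eq:rot},
\[
\tb(L)-\rot(L)=-\chi(F)+2\bigl(\chi(R_-)-m\bigr),
\]
so $\chi(R_-)=m$. Now $R_-$ meets $\partial F$ in exactly $m$ arcs. A component of $R_-$ that contains $j$ of these arcs has Euler characteristic at most $j$, since no component is an interior disk. Equality must therefore hold for every component, and this leaves only the two stated possibilities.
\end{proof}

Define the \emph{weight} of $F$ to be the number of points in which its closed dividing curves meet the crossing arcs. Among all members of the given marked Legendrian isotopy class for which $F$ is convex, choose one of least weight. We will show that $R_-$ contains no annulus.

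We may shrink the half-disks until they miss the crossing arcs. By minimality, there is no bigon between a crossing arc and a closed dividing curve. So the crossing arcs meet each annulus of $R_-$ only in spanning arcs. Each annulus does meet a crossing arc, because its boundary is not contractible. The annuli are thus cut into rectangles, which we call \emph{strips}. Each strip lies in one of the disks $F_v$.

\subsection{The handlebody $H$}
Realize $H=F\times[-1,1]$ in an invariant neighborhood of $F$, with corners rounded. As in the proof of Lemma~\ref{lem:upper}, the boundary parallel arcs combine into a multicurve on $\partial H$ parallel to $\partial F\times\{0\}$. We straighten this multicurve, identify it with the model link $K\subset\partial H$, and call it the \emph{suture}. The rest of the dividing set $\Gamma_{\partial H}$ consists of two copies of each closed dividing curve of $F$, one on each side of the suture.

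In this picture the Legendrian link $L\subset\partial H$ oscillates about the suture like a sine wave. It divides $\partial H$ into two convex Seifert surfaces $F^+$ and $F^-$. Each is a parallel copy of $F$ and has the same weight.

The curve $m_x=\partial(c_x\times[-1,1])$ consists of two copies of $c_x$. It crosses the suture at a point $p_x$ on the overstrand and at a point $p_x'$ on the understrand.

\begin{lemma}\label{lem:nobypass}
Suppose that $c_x$ meets an annulus of $R_-$. Then there is no bypass outside $H$ whose attaching arc lies in $m_x$.
\end{lemma}

\begin{proof}
Let $\delta\subset m_x$ be an attaching arc. Suppose first that its middle point is not $p_x$ or $p'_x$. We claim that there is no bypass along $\delta$ on either side of $\partial H$.

If $\delta$ misses the suture, then it lies in one of $F^\pm$ and meets only closed dividing curves. Pushing that surface across a bypass along $\delta$ would lower the weight by two.

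Otherwise $\delta$ starts on the suture and runs once across a copy of an annulus $A$, say the copy in $F^+$. Slide the waves of $L$ along the suture until $\delta$ lies in the interior of $F^+$. This is an isotopy through curves transverse to $\Gamma_{\partial H}$, so it preserves the marked Legendrian class. Now $\delta$ meets three different components of the dividing set of $F^+$, namely one arc and the two curves of $\partial A$. A bypass along $\delta$, from either side, would merge them into a single arc and leave the other closed curves unchanged. The weight would again drop. This proves the claim.

Next, Legendrian realize $m_x$ and make the disk $c_x\times[-1,1]$ convex. The curve $m_x$ meets $\Gamma_{\partial H}$ at least six times, so this disk has at least two boundary parallel dividing arcs. By the claim, they can only straddle $p_x$ and $p_x'$. Hence there are bypasses inside $H$ along the two attaching arcs with these middle points. By tightness there is none outside $H$ along either arc.
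\end{proof}

\subsection{The ball above the diagram}
The handlebody $H$ is a regular neighborhood of the plane graph $G$. The curve $m_x$ is a meridian of the tube around the edge through $x$, with $p_x$ at the top and $p_x'$ at the bottom. Let $P$ be the planar surface obtained from $\partial H$ by removing a thin neighborhood of the copy of $G$ that runs along the bottom of $H$.

The components of $\partial P$ bound disjoint disks in $N$, one for each face of $G$. These disks together with $P$ form a sphere $S$, which bounds the ball $U\subset N$ that lies above the diagram. Every component of $\partial P$ crosses the suture. We can therefore Legendrian realize $\partial P$, make the disks convex, and round the corners. Then $S$ is convex, and its dividing set $\Gamma$ is a single circle that agrees with $\Gamma_{\partial H}$ on $P$. We view $S$ from $U$.

Let $\widehat F_v$ be the copy of $F_v$ on $\partial H$ that faces upward. It is $F_v\times\{1\}$ if $v$ is positive and $F_v\times\{-1\}$ if $v$ is negative. It lies in $P$ except for small neighborhoods of its corners $p_x'$. So every strip has a copy in some $\widehat F_v\cap P$, and from now on we identify the strip with this copy.

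The arc $\pi_x=m_x\cap P$ climbs one copy of $c_x$ to $p_x$ and descends the other. Its two halves are sides of the two disks $\widehat F_v$ at the ends of the edge through $x$. The half twist in the band gives the following rule.
\begin{enumerate}
\item[($*$)] If $\pi_x$ is traversed in either direction, then the disk $\widehat F_v$ along its first half lies on the right, and the disk along its second half lies on the left.
\end{enumerate}
What matters is that the rule is the same at every crossing. This is where we use that $D$ is alternating.

Suppose that $c_x$ meets an annulus, and orient $\pi_x$ in either way. Consecutive points of $\pi_x\cap\Gamma$ bound segments in the sense of Section~\ref{sec:back}. By Lemma~\ref{lem:nobypass}, there is no bypass in $U$ along any two consecutive segments. Lemma~\ref{lem:sphere} then has two consequences.
\begin{enumerate}
\item[(A)] If a point of $\Gamma\setminus\pi_x$ is to the left of one segment of $\pi_x$, then it is to the left of all later segments.
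\item[(B)] Let $o\in\Gamma\setminus\pi_x$ be close to $p_x$, and let $e$ be a segment of $\pi_x$ that does not have $p_x$ as an end. Then $o$ is to the right of $e$ if $e$ is in the first half of $\pi_x$, and to the left of $e$ if $e$ is in the second half.
\end{enumerate}
Indeed, (A) follows by repeated use of Lemma~\ref{lem:sphere}\eqref{sph1}. Lemma~\ref{lem:sphere}\eqref{sph2} gives (B) for the nearest such segment on each side of $p_x$, and (A) extends it to the others.

\begin{proof}[Proof of Theorem~\ref{thm:standard}]
Suppose that $R_-(F)$ contains an annulus. Orient its core, and let $\sigma_i$, for $i\in\mathbb Z/\ell$, be its strips in cyclic order. Each $\sigma_i$ is a rectangle in one of the two disks $R_\pm(S)$, with two opposite sides on $\Gamma$. Its other two sides are segments, which we call its \emph{entrance} and its \emph{exit}.

Choose a crossing $x_0$ through which the annulus passes, and a point $o\in\Gamma$ close to $p_{x_0}$ that lies on none of the arcs $\pi_x$. Since $o$ is on the suture, it is not on the boundary of any strip. Removing $\sigma_i$ from the disk that contains it leaves two pieces, one beyond the entrance and one beyond the exit. Say that $o$ is \emph{ahead of} $\sigma_i$ if it lies on the piece beyond the exit. This holds exactly when the exit separates $o$ from $\sigma_i$. It also holds exactly when $o$ and $\sigma_i$ are on the same side of the entrance.

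Let $x$ be the crossing between $\sigma_i$ and $\sigma_{i+1}$. The exit $e$ of $\sigma_i$ and the entrance $e'$ of $\sigma_{i+1}$ are the two copies of one subarc of $c_x$. They lie in different halves of $\pi_x$, and neither has $p_x$ as an end. Orient $\pi_x$ so that $e$ comes first. By ($*$), the strip $\sigma_i$ is on the right of $e$ and the strip $\sigma_{i+1}$ is on the left of $e'$. Consequently
\begin{align*}
o\text{ is ahead of }\sigma_i&\iff o\text{ is to the left of }e,\\
o\text{ is ahead of }\sigma_{i+1}&\iff o\text{ is to the left of }e'.
\end{align*}
By (A), if $o$ is ahead of $\sigma_i$ then it is ahead of $\sigma_{i+1}$. The strips form a cycle, so $o$ is ahead of all of them or of none.

Now choose $i$ so that $x=x_0$. By (B), the point $o$ is to the right of $e$ and to the left of $e'$. It is therefore ahead of $\sigma_{i+1}$ but not ahead of $\sigma_i$, which is a contradiction. Thus $R_-(F)$ contains no annulus, and $F$ is standard by Lemma~\ref{lem:annuli}.
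\end{proof}

\end{document}
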